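# Self-similar implosion for the three-dimensional compressible Navier–Stokes equations with arbitrary power-law viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the barotropic compressible Navier–Stokes equations in three dimensions, with pressure $K\rho^\gamma$ and viscosities proportional to $\rho^\alpha$. For every $\alpha$ and all sufficiently large $\gamma$, we construct a smooth backward self-similar solution of the full viscous system. From it we obtain solutions on $\mathbb R^3$ and on the torus that start from smooth finite-energy data, stay away from vacuum, and implode in finite time. In particular, large-data global regularity fails for every physically admissible power-law Bresch–Desjardins viscosity, including $\mu=\rho$, $\lambda=0$, when $\gamma$ is large. The result is also new for constant viscosities.

## 1. Introduction

We study

$$
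\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad 
\rho(\partial_tu+u\cdot\nabla u)+\nabla(K\rho^\gamma)=\operatorname{div}(\rho^\alpha\,\mathbb Su),
\tag{1.1}
$$

where $\mathbb Su=\mu_0(\nabla u+\nabla u^\top)+\lambda_0(\operatorname{div}u)I$ and

$$
K>0,\qquad \mu_0>0,\qquad 2\mu_0+\lambda_0>0,\qquad \alpha\in\mathbb R. \tag{1.2}
$$

The classical system has $\alpha=0$. The Bresch–Desjardins (BD) relation [1] is $\lambda_0=2(\alpha-1)\mu_0$. Under this relation, the physical condition $2\mu_0+3\lambda_0\ge0$ means $\alpha\ge2/3$.

Huang and Meng [2] prove large-data global regularity for BD systems with an added capillary term, in a range of parameters. They point out that, without capillarity, it is a longstanding open problem whether arbitrarily large smooth data generate global smooth solutions in higher dimensions. We show that in three dimensions the answer is negative.

### Previous results

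*Regularity.* For BD viscosities, large radial data give global smooth solutions in various ranges of $(\alpha,\gamma)$; see Huang–Meng–Zhang [3], Chen–Zhang–Zhu [4], Gu–Huang [5], Lei [6] and Huang–Li [7]. For $\mu=\rho$, $\lambda=0$ in three dimensions, the range is $1<\gamma<3$ [4, 5].

*Implosion.* For $\alpha=0$, Merle, Raphaël, Rodnianski and Szeftel [8] proved implosion for $1<\gamma<1+2/\sqrt3$, outside a possible countable exceptional set. The exponents $7/5$ and $5/3$ were treated in [9] and [10], and nonradial and periodic flows in [11]. Chen, Liu and Zhu [12] reached $0<\alpha<\alpha^*(\gamma)<1/2$, again for $\gamma<1+2/\sqrt3$. There are versions with capillarity (for $\alpha<1/2$) and with heat conduction [13]. All these works perturb an Euler profile, with viscosity negligible at the singularity. None covers a physically admissible BD law.

*Other breakdown.* For $\alpha>1$, breakdown is known for certain data containing vacuum (see the references in [12]), and through vacuum formation at the wall of a ball [7].

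*Self-similarity.* For $\alpha=0$, Lei and Xin [14] used the scaling symmetry of (1.1) to exclude small type I singularities. Germain, Iwabuchi and Léger [15] excluded backward self-similar solutions of the heat-conducting system under smallness or integrability assumptions.

### New results

Put

$$
a=\frac1{\gamma-\alpha},\qquad b=\frac{1+(1-\alpha)a}{2},\qquad \kappa=\frac{4\mu_0}{2\mu_0+\lambda_0},\qquad \langle y\rangle=(1+|y|^4)^{1/4},
$$

and write $\tau=T-t$.

**Theorem 1 (exact self-similar blow-up).** Assume (1.2). There is $\gamma_0=\gamma_0(\alpha,\kappa)$ such that the following holds for every $\gamma\ge\gamma_0$. There are a smooth radial function $R>0$ and a smooth vector field $U(y)=-f(|y|)y$ on $\mathbb R^3$ for which

$$
\rho_*=\tau^{-a}R(x/\tau^b),\qquad u_*=\tau^{b-1}U(x/\tau^b)
$$

solves (1.1) for $t<T$. Moreover $|b-\frac12|\le\frac1{20}$, $0<f\le\frac1{10}$, and for all $j\ge0$,

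$$
R\asymp\langle y\rangle^{-a/b},\qquad 
|\nabla^{j+1}\log R|\le C_j\langle y\rangle^{-j-1},\qquad 
|\nabla^jU|\le C_j\langle y\rangle^{1-1/b-j}. \tag{1.3}
$$

**Theorem 2 (implosion from smooth data without vacuum).** Let $\gamma\ge\gamma_0$ and $\rho_\infty>0$, and let $\Omega$ be $\mathbb R^3$ or $\mathbb T^3$. There are $T>0$ and a solution of (1.1) with

$$
(\rho-\rho_\infty,u)\in C([0,T);H^\infty(\Omega)),\qquad 
(\rho-\rho_\infty,u)|_{t=0}\in C_c^\infty(\Omega),\qquad 
\inf_{[0,T)\times\Omega}\rho>0,
$$

such that, locally uniformly in $y$ as $t\uparrow T$,

$$
\tau^a\rho(t,\tau^by)\to R(y),\qquad \tau^{1-b}u(t,\tau^by)\to U(y).
$$

As $t\uparrow T$ we have $\|\rho(t)\|_\infty\asymp\tau^{-a}$ and $\|u(t)\|_\infty\asymp\tau^{b-1}$. Both $\rho$ and $u$ stay bounded outside every neighbourhood of the origin. On $\mathbb R^3$ the solution is radial.

These theorems remove the restriction on $\alpha$ in the known implosion results. They also show that the radial regularity theory for BD viscosities cannot extend to all $\gamma$. For constant viscosities they give implosion for exponents beyond $1+2/\sqrt3$. To our knowledge, Theorem 1 provides the first smooth, spatially decaying backward self-similar solutions of (1.1), the compressible analogue of Leray's scenario.

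Some lower bound on $\gamma$ is necessary in general, by [4]. We do not compute $\gamma_0$. We make no claim about stability, about two dimensions, or about the capillary system.

### Idea of the proof

For large $\gamma$, the fluid behind a converging compression front is nearly incompressible. A strong front accelerates like Rayleigh's collapsing cavity [16] and overcomes viscosity, while a weak front does not. Zababakhin [17] found a similar threshold for an empty bubble in an incompressible viscous liquid. We locate the self-similar solution between the two behaviours by Ważewski's shooting method. The main tool is an almost conserved Bernoulli function.

The passage to finite energy follows the familiar scheme of weighted estimates, finitely many unstable modes and Brouwer's theorem, as in [8, 9, 11]. It needs no information about the location of the unstable eigenvalues.

## 2. Construction of the profile

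### 2.1. The profile equations

The change $(\rho,u)\mapsto(c_1\rho(t,x/c_2),\,c_2u(t,x/c_2))$ multiplies $K$ by $c_2^2c_1^{1-\gamma}$ and $(\mu_0,\lambda_0)$ by $c_2^2c_1^{1-\alpha}$. Since $\gamma\ne\alpha$, it suffices to prove Theorem 1 with $2\mu_0+\lambda_0=1$ and one value of $K$ of our choice. We take

$$
R(0)=1,\qquad K=ae^{-L},
$$

and use $L$ as the shooting parameter.

Let $r=|y|$, let $V$ be the radial component of $U$, and let $D=V'+2V/r$. The profile equations are

$$
aR+(br+V)R'+RD=0,
$$
$$
R\big[(1-b)V+(br+V)V'\big]+(KR^\gamma)'=(R^\alpha D)'-\kappa(R^\alpha)'\,V/r .
$$

Write $R=e^{a\Theta}$, $V=-arF$, $D=-aQ$, and set

$$
H=e^{\Theta-L},\quad \nu=e^{(\alpha-1)a\Theta},\quad z=\frac{r^2}{\nu},\quad w=b-aF,\quad g=3b-1-2aF .
$$

A dot denotes $r\,d/dr$. Since $\gamma a=1+\alpha a$, the equations become

$$
\dot F=Q-3F,\qquad w\dot\Theta=Q-1, \tag{2.1}
$$
$$
\dot Q=z(wQ-gF)-\dot\Theta\big[(1+\alpha a)H+\alpha a(Q-\kappa F)\big]. \tag{2.2}
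$$

This system also makes sense for $a=0$.

Define

$$
\Sigma=\nu(H+Q),\qquad B=\Sigma-r^2F\Big(b-\frac{aF}2\Big).
$$

By (2.2), $\dot\Sigma=r^2(wQ-gF)-a\dot\Theta(\Sigma-\alpha\kappa\nu F)$. By (2.1), the dot derivative of $r^2F(b-aF/2)$ is $r^2(wQ-bF+2aF^2)$. Subtracting gives the Bernoulli identity

$$
\dot B=-a\Big[(1-\alpha)r^2F+(\Sigma-\alpha\kappa\nu F)\,\dot\Theta\Big]. \tag{2.3}
$$

We work in the parameter set

$$
\mathcal P=\{(a,L):\ a\ge0,\ L\ge L_0,\ aL\le\epsilon\},
$$

where $L_0$ is large and $\epsilon$ is small, both depending only on $\alpha,\kappa$. In particular $a\le\epsilon$ and $|b-\frac12|\le\frac1{20}$. In this section, except in Lemma 5, the constants $c,C>0$ and those implicit in $O(\cdot)$ depend only on $\alpha,\kappa$. They do not depend on $L_0$ or $\epsilon$.

### 2.2. The solution near the origin

Put $h=e^{-L}$. At $r=0$, the right sides of the equations for $(\dot F,\dot Q,\dot\Theta)$ vanish at $(F,Q,\Theta)=(\frac13,1,0)$. Their Jacobian there has eigenvalues

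$$
-3,\qquad 0,\qquad -\frac{(1+\alpha a)h+\alpha a(1-\kappa/3)}{b-a/3}.
$$

For small $(a,h)$, none is a positive even integer. The Briot–Bouquet theorem, applied in the variable $r^2$, gives a unique solution that is analytic in $r^2$ and takes this initial value. It depends analytically on $(a,h)$. The corresponding $R$ and $U$ are smooth at $y=0$.

For $a=h=0$, (2.3) gives $B\equiv1$. Thus $Q=1+r^2F/2$, and

$$
F=\sum_{n\ge0}c_nr^{2n},\qquad c_0=\tfrac13,\qquad c_n=\frac{c_{n-1}}{4n+6}.
$$

This solution is global and satisfies $(Q-1)/r^2\ge1/6$.

Fix $r_0$ by $r_0^2=64+16|\alpha\kappa|$. By continuous dependence, for $(a,L)\in\mathcal P$ the solution exists on $[0,r_0]$ and satisfies $Q>1$ and $F,\Theta\le C$ on $(0,r_0]$. At $r_0$ we also have

$$
0<B<2,\qquad H<1,\qquad \tfrac14r^2F<\Sigma<r^2F .
$$

By (2.1), the dot derivative of $r^3(F-\frac13)$ is $r^3(Q-1)=r^3w\dot\Theta$. So, as long as $Q>1$ and $0<w\le1$, the function $\Theta$ increases and

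$$
\tfrac13<F(r)\le\tfrac13+(r'/r)^3F(r')+\Theta(r)-\Theta(r')\qquad(0\le r'\le r). \tag{2.4}
$$

In particular $F\le\frac13+\Theta$.

### 2.3. The compression front

**Lemma 3.** For $(a,L)\in\mathcal P$ there is a finite $r_1>r_0$ such that $Q>1$ on $(0,r_1)$ and $Q(r_1)=1$. On $[0,r_1]$ we have $0<F\le3L$ and $0\le\Theta\le2L$. At $r_1$,

$$
F\ge cL,\qquad z\ge32,\qquad H\le6Lr_1^2,\qquad B\le r_1^2\,(C-c\,aL^2). \tag{2.5}
$$

*Proof.* Let $r_c>r_0$ be the first radius where $H=Q$, with $r_c=\infty$ if there is none. Let $[r_0,r_1)$ be the maximal interval on which the solution exists and

$$
Q>1,\qquad r<64r_c,\qquad aF<\tfrac1{10},\qquad \tfrac12<\nu<2,\qquad \tfrac14r^2F<\Sigma<r^2F. \tag{2.6}
$$

On this interval $\frac13\le w\le1$, and by the choice of $r_0$,

$$
\tfrac18r^2F\le H+Q\le2r^2F,\qquad \tfrac18r^2F\le\Sigma-\alpha\kappa\nu F\le2r^2F. \tag{2.7}
$$

*Step 1: upper bounds.* For $r\le r_c$ we have $Q\ge H$, so $Q\ge r^2F/16\ge4F$. Together with $F>\frac13$, this gives

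$$
F\le\tfrac14Q\le\dot F\le\dot\Theta\le3Q\le12\dot F\qquad(r\le r_c). \tag{2.8}
$$

For $r_c\le r<64r_c$ we have $\dot F\ge-3F$. Hence

$$
F(r')/r'\le64^4\,F(r)/r\qquad(r_0\le r'\le r<r_1). \tag{2.9}
$$

Taking $r'=r_0$ gives $r\le CF$. By (2.7) and (2.4),

$$
e^{\Theta-L}\le2r^2F\le C(1+\Theta)^3.
$$

For $L_0$ large this forces $\Theta\le2L$, and therefore $F\le3L$ and $r\le CL$. So $r_1$ is finite, the solution is bounded, and it extends beyond $r_1$. Also $aF\le3\epsilon$ and $|\log\nu|\le2|\alpha-1|\epsilon$.

Integrating (2.3) and using (2.7) and (2.9), we get

$$
|B(r)-B(r_0)|\le Ca(1+\Theta)\,r^2F\le C\epsilon\,r^2F .
$$

Since $0<B(r_0)<2\le r^2F/10$, it follows that

$$
\tfrac12-C\epsilon\le\frac{\Sigma}{r^2F}\le\tfrac35+C\epsilon .
$$

Thus the last three conditions in (2.6) still hold strictly at $r_1$. Either $Q(r_1)=1$ or $r_1=64r_c$.

*Step 2: $Q$ returns to $1$.* Since $Q\ge4F>\frac43$ for $r\le r_c$, we must have $r_c<r_1$. A subscript $c$ denotes values at $r_c$. From $H_c=Q_c>1$ we get $\Theta_c>L$. By (2.8), $\Theta_c\le C+12F_c$, so $F_c\ge L/13$. By (2.7), $H_c\ge r_c^2F_c/16$. Therefore, on $[r_c,r_1]$,

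$$
1\le e^{\Theta-\Theta_c}=\frac H{H_c}\le32\Big(\frac r{r_c}\Big)^2\frac F{F_c}. \tag{2.10}
$$

The right side is at most $C$, so $\Theta-\Theta_c\le C$. Then (2.4) gives $F\le(r_c/r)^3F_c+C$. Substituting this back into (2.10) yields

$$
1\le 32\,\frac{r_c}{r}+\frac CL .
$$

For $L_0$ large this excludes $r=64r_c$. Hence $Q(r_1)=1$, and $F(r_1)\ge64^{-3}F_c\ge cL$. The bounds on $z$ and $H$ follow from (2.6) and (2.7).

*Step 3: the drop in $B$.* Integrate (2.3) over $[r_0,r_1]$. The first term contributes at most $CaLr_1^2\le Cr_1^2$. The second term is nonpositive throughout, and we keep only the subinterval of $[r_0,r_c]$ on which $F$ rises from $F_c/2$ to $F_c$. This subinterval exists because $F(r_0)\le C<F_c/2$.

By (2.8), $F/r$ is nondecreasing there, so $r\ge r_c/2\ge r_1/128$. Also $\dot\Theta\ge\dot F$. Hence

$$
B(r_1)\le2+Cr_1^2-c\,a\,r_1^2\int_{F_c/2}^{F_c}F\,dF\le r_1^2\,(C-c\,aL^2).\qquad\square
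$$

### 2.4. The strip $0<Q<1$

Whenever $0<F\le3L$, both $w$ and $g$ equal $\frac12+O(\epsilon)$. By (2.2),

$$
\dot Q=z(w-gF)\quad\text{when }Q=1, \tag{2.11}
$$

which is negative if $F\ge2$. Since $F_1:=F(r_1)\ge cL>2$, the solution enters the strip $0<Q<1$ transversally at $r_1$.

While it remains in the strip, (2.1) gives

$$
F_1\Big(\frac{r_1}r\Big)^3\le F\le\min\Big\{F_1,\ \frac13+F_1\Big(\frac{r_1}r\Big)^3\Big\},\qquad -3\le\dot\Theta<0,\qquad \dot z\ge z . \tag{2.12}
$$

So the solution continues to exist as long as it stays in the strip. Let $r_2\in(r_1,\infty]$ be its exit radius. For $i=0,1$, let $\mathcal E_i\subset\mathcal P$ be the set of parameters for which $r_2<\infty$ and $Q(r_2)=i$.

**Lemma 4.** Every exit is transversal. Consequently, $\mathcal E_0$ and $\mathcal E_1$ are disjoint and relatively open in $\mathcal P$.

*Proof.* Suppose $Q=1$ and $\dot Q=0$ at $r_2$. By (2.11), $F=w/g=1+O(\epsilon)$, so $\dot F=1-3F<0$. Differentiating (2.2) gives

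$$
\ddot Q=z(-a-g+2aF)\dot F>0.
$$

Thus $Q$ has a strict local minimum at $r_2$. This contradicts $Q<1$ just before $r_2$.

Suppose instead that $Q=\dot Q=0$ at $r_2$, and put $P=zwgF>0$. At this point $\dot\Theta=-1/w$ and $\dot F=-3F$, so

$$
\dot H=(-2+O(\epsilon))H,\qquad \dot P=(-1+O(\epsilon))P .
$$

Equation (2.2) reads $0=-P+(1+\alpha a)H-\alpha\kappa aF$. Since $z\ge32$, we have $aF=O(\epsilon)P$, and therefore $H=(1+O(\epsilon))P$. Differentiating $w$ times (2.2) gives

$$
w\ddot Q=-\dot P+(1+\alpha a)\dot H-\alpha\kappa a\dot F=(-1+O(\epsilon))P<0 .
$$

Thus $Q$ has a strict local maximum at $r_2$. This contradicts $Q>0$ just before $r_2$.

Openness follows from transversality at $r_1$ and $r_2$ and continuous dependence on the parameters. $\square$

**Lemma 5.** If $r_2=\infty$, then as $r\to\infty$,

$$
H\asymp r^{-1/b},\qquad (r\partial_r)^j(F,Q,H)=O(r^{-1/b})\quad\text{for all }j\ge0 .
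$$

*Proof.* Here constants may depend on the solution. By (2.12), $F,Q,H$ are bounded, $z$ is increasing, and $z\ge cr$. Put $Z=Q-gF/w$. Then

$$
\dot F=-\frac{1-aF}{b-aF}\,F+Z\le-\frac Fb+Z,\qquad \dot Z=zwZ+\mathcal G(F,Q,H), \tag{2.13}
$$

where $\mathcal G$ is smooth and $\mathcal G(0,0,0)=0$. Integrating from infinity, and using $w\ge\frac13$ and the monotonicity of $z$, gives the following fact.

(∗) If $\varphi$ is bounded and $\dot\varphi=zw\varphi+O(r^{-p})$ with $p\ge0$, then $\varphi=O(r^{-p}/z)$.

Applying (∗) with $p=0$ gives $Z=O(1/r)$. Since $1/b>1$, (2.13) gives $F=O(1/r)$, and so $Q=O(1/r)$. Therefore $\dot\Theta=-1/b+O(1/r)$. It follows that

$$
H\asymp r^{-1/b},\qquad z=r^2e^{(2b-1)\Theta}\asymp r^{1/b}.
$$

Applying (∗) with $p=1$ gives $Z=O(r^{-1-1/b})$. By (2.13) again, $F,Q=O(r^{-1/b})$. This is the case $j=0$.

Assume the bounds up to order $j$. By (2.1) they hold at order $j+1$ for $F$ and $H$, and the dot derivatives of $zw$ up to order $j$ are $O(z)$. Let $Z_i=(r\partial_r)^iZ$. For $i=0,\dots,j$ in turn, $Z_i$ is bounded and satisfies $\dot Z_i=zwZ_i+O(r^{-1/b})$, so (∗) gives $Z_i=O(r^{-2/b})$. The equation for $Z_j$ then gives $Z_{j+1}=O(r^{-1/b})$. This proves the bound of order $j+1$ for $Q$. $\square$

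### 2.5. Proof of Theorem 1

**Weak fronts exit through $Q=1$.** Take $(a,L)=(0,L_0)$. By (2.3), $B$ is constant, so

$$
H+Q=1+e^{-L_0}+\tfrac12r^2F .
$$

In particular $H+Q>1$, and Lemma 5 shows that $r_2<\infty$. If $Q(r_2)=0$, then $\dot Q=2H-\frac12r^2F>0$ at $r_2$, which is impossible at such an exit. Thus $(0,L_0)\in\mathcal E_1$. By Lemma 4, $(a,L_0)\in\mathcal E_1$ for all small $a$.

**Strong fronts exit through $Q=0$.** Take $L=\epsilon/a$, with $\epsilon$ now fixed and $a$ small. Put $r_3=r_1(F_1/2)^{1/3}$, and suppose that $r_2\ge r_3$. On $[r_1,r_3]$, (2.5) and (2.12) give

$$
r^2F\le 2F_1r_1^3/r\le6Lr_1^2,\qquad H\le6Lr_1^2,\qquad -\log(2L)\le\Theta\le2L .
$$

Hence $\nu\le2$, and (2.3) gives $|\dot B|\le CaLr_1^2\le Cr_1^2$. Using (2.5) and $F(r_3)\le3$, we obtain

$$
0<\Sigma(r_3)\le B(r_3)+r_3^2F(r_3)\le r_1^2\big(-c\,\epsilon L+C\log L+CL^{2/3}\big).
$$

This is false for large $L$, that is, for small $a$. So $r_2<r_3$, and $F(r_2)>2$ by (2.12). By (2.11), the exit cannot be through $Q=1$. Thus $(a,\epsilon/a)\in\mathcal E_0$.

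**Conclusion.** For each sufficiently small $a>0$, the connected segment $\{a\}\times[L_0,\epsilon/a]$ meets both of the disjoint open sets $\mathcal E_0$ and $\mathcal E_1$. It therefore contains a parameter lying in neither, for which $r_2=\infty$. The corresponding solution is global, and $0<f=aF\le3\epsilon\le\frac1{10}$. Lemma 5 and (2.1) give (1.3). $\square$

## 3. A weighted energy estimate

Fix $\gamma\ge\gamma_0$ and a profile from Theorem 1. Constants may now depend on them and on $\rho_\infty$, but not on $T\le1$.

### 3.1. The perturbation equations

In terms of $\theta=\log\rho$, system (1.1) is

$$
\begin{aligned}
&\partial_t\theta+u\cdot\nabla\theta+\operatorname{div}u=0,\\
&\partial_tu+u\cdot\nabla u+\gamma Ke^{(\gamma-1)\theta}\nabla\theta=e^{(\alpha-1)\theta}\big(\operatorname{div}\mathbb Su+\alpha(\mathbb Su)\nabla\theta\big).
\end{aligned}\tag{3.1}
$$

We use the standard local theory for symmetrizable hyperbolic–parabolic systems [18]. Data with $(\theta-\log\rho_\infty,u)\in H^\infty$ generate a unique $H^\infty$ solution. It depends continuously on the data and continues as long as its $H^5$ norm stays bounded.

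The scaling $(\rho,u)\mapsto(\Lambda^a\rho,\Lambda^{1-b}u)(\Lambda t,\Lambda^bx)$ preserves (1.1) and the profile. In the periodic case we may therefore assume that the torus contains the ball $B_5$.

Choose a smooth radial cutoff $\chi$, equal to $1$ near $\overline{B_1}$ and supported in $B_2$. Choose a radial function $\psi$, smooth away from $0$, with $|\nabla\psi|\le1$, such that $\psi=|x|$ on $B_2$, $2\le\psi\le3$ outside $B_2$, and $\psi=3$ outside $B_4$. Set

$$
\bar\theta=\chi\log\rho_*+(1-\chi)\log\rho_\infty,\qquad \bar u=\chi u_*,\qquad \bar\nu=e^{(\alpha-1)\bar\theta},
$$
$$
d=(\tau^{4b}+\psi^4)^{1/4},\qquad \omega=d^{-1/b},\qquad y=x/\tau^b,\qquad D_t=\partial_t+\bar u\cdot\nabla .
$$

We call this the *truncated* background. The *exact* background is given by the same formulas with $\Omega=\mathbb R^3$, $\chi\equiv1$ and $\psi=|x|$. The two agree on $B_1$, where $d=\tau^b\langle y\rangle$.

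Given a positive weight $q$, say that a function has *type $q$* if its $j$-th spatial derivatives are bounded by $C_jq\,d^{-j}$ for every $j$, uniformly in $\tau$. We have $(1-\alpha)a=2b-1$ and $(\gamma-1)a=2-2b$. So (1.3) shows that, for either background,

$$
\bar u,\quad\nabla\bar\theta,\quad\bar\nu,\quad e^{(\gamma-1)\bar\theta}\qquad\text{have types}\qquad\omega d,\quad d^{-1},\quad\omega d^2,\quad\omega^2d^2 .
$$

Moreover $\bar\nu\asymp\omega d^2$, $|\nabla d|\le1$, and $|D_t\log d|\le C\omega$. The last bound uses $4b>1$.

The perturbation $(\phi,v)=(\theta-\bar\theta,u-\bar u)$ satisfies

$$
\begin{aligned}
&D_t\phi+\operatorname{div}v+v\cdot\nabla\bar\theta=-v\cdot\nabla\phi+e_1,\\
&D_tv-\bar\nu\operatorname{div}\mathbb Sv+A_0v+A_1\nabla v+A_2\phi+A_3\nabla\phi=N+e_2 .
\end{aligned}\tag{3.2}
$$

The terms have the following structure.

- The coefficients $A_0,A_1,A_2,A_3$ have types $\omega,\ \omega d,\ \omega^2d,\ \omega^2d^2$.
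- The errors $e_1,e_2$ vanish for the exact background. For the truncated background they are supported in $1\le|x|\le2$, and each spatial derivative is bounded uniformly in $\tau$. To see this, use (3.1) to replace time derivatives of $(\log\rho_*,u_*)$ by spatial ones.
- The quantity $N/(\omega^2d)$ is a finite sum of terms. Each is a coefficient of type $1$, times a smooth function of $\phi$, times a product of at least two factors from
$$
\phi,\quad d\nabla\phi,\quad v/(\omega d),\quad \nabla v/\omega,\quad d\nabla^2v/\omega .
$$
Each product contains at most two derivatives in total.

The *linearized system* is (3.2) with zero right sides.

### 3.2. The estimate

Let $\eta=\tau\omega\in(0,1]$. For parameters $k,m,M,Y$, define

$$
\Phi_j=d^j|\nabla^j\phi|,\qquad \Psi_j=\frac{d^j|\nabla^jv|}{\omega d},\qquad W=d^{-2m-3}e^{M\eta},\qquad 
E=\int W\sum_{j\le k}(\Phi_j^2+\Psi_j^2)\,dx,
$$
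$$
\mathcal D=\int\omega W\Big(\sum_{j\le k}\Phi_j^2+\sum_{j\le k+1}\Psi_j^2\Big)dx,\qquad 
\mathcal I=\int_{|y|\le Y}\omega W(\Phi_0^2+\Psi_0^2)\,dx .
$$

Here $\nabla^j$ is the full tensor of $j$-th derivatives. Sobolev's inequality on the ball of radius $d(t,x)/2$ about $x$ gives

$$
\Phi_j+\Psi_j\le Cd^m\sqrt E\qquad(j\le k-2). \tag{3.3}
$$

In the next lemma, solutions are of class $H^\infty$ for the truncated background and of Schwartz class for the exact one.

**Lemma 6.** For $m\in\mathbb R$ there is $k_0(m)\ge5$, locally bounded in $m$, with the following property. For each $k\ge k_0(m)$ there are $M,Y,c,C,\epsilon_1>0$ such that, for small $\tau$:

(i) Solutions of the linearized system, about either background, satisfy
$$\frac{dE}{dt}+c\mathcal D\le C\mathcal I .$$

(ii) If $m\ge0$, solutions of (3.2) about the truncated background satisfy
$$\frac{dE}{dt}+c\mathcal D\le C\mathcal I+C\qquad\text{whenever }E\le\epsilon_1 .$$

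*Proof.* In this proof $c_0,C_0$ are independent of $k$ and $M$, and $C_k$ is independent of $M$.

*Damping from the weight.* Where the background is exact, $\eta=\langle y\rangle^{-1/b}$ and $D_ty=\tau^{-1}(b-f)y$. Thus

$$
D_t\eta=-\omega\,\frac{b-f}{b}\,\frac{|y|^4}{1+|y|^4}.
$$

For $|x|\ge1$ we have $D_t\eta=-\omega+\tau D_t\omega=-\omega(1+O(\tau))$. Since $b-f\ge\frac13$, it follows that everywhere

$$
D_t\eta\le-c_0\,\omega\min(1,|y|^4).
$$

*Damping near the origin.* Differentiate the linearized equations $j\le k$ times and compute $dE/dt$. Let $\lambda_{\min}$ be the least eigenvalue of the symmetric part of $\nabla\bar u$. At order $k$ in $\phi$, the weight $d^{2k}$ and the leading part of the commutator $[\nabla^k,\bar u\cdot\nabla]$ contribute at most

$$
\int\omega W\,k\beta\,\Phi_k^2,\qquad \beta=2\omega^{-1}(D_t\log d-\lambda_{\min}).
$$

The function $\beta$ is bounded. On $B_1$ it is a continuous function of $y$ alone, with value $-2(b-f(0))\le-\frac23$ at $y=0$. So $\beta\le-\frac12$ for $|y|\le y_0$, where $y_0\in(0,1)$ is independent of $k$.

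*Viscosity.* By (1.2) and Plancherel's theorem,

$$
-\int\varphi\cdot\operatorname{div}\mathbb S\varphi\ge\min(\mu_0,2\mu_0+\lambda_0)\int|\nabla\varphi|^2.
$$

Applying this to $q\varphi$, for a positive weight $q$, gives

$$
\int q^2\varphi\cdot\operatorname{div}\mathbb S\varphi\le-c_0\int q^2|\nabla\varphi|^2+C_0\int|\nabla q|^2|\varphi|^2 .
$$

Take $\varphi=\nabla^jv$ and $q^2=Wd^{2j}(\omega d)^{-2}\bar\nu$, so that $|\nabla q|\le C_k(1+M\eta)q/d$. The principal viscous term at order $j$ is then at most

$$
\int\omega W\big[-c_0\Psi_{j+1}^2+C_k(1+M\eta)^2\Psi_j^2\big].
$$

*Coupling.* Integrate the term $A_3\nabla^{j+1}\phi$ by parts once. Together with the term $\nabla^j\operatorname{div}v$, it contributes at most

$$
\int\omega W\big[C_0\Phi_j\Psi_{j+1}+C_k(1+M\eta)\Phi_j\Psi_j\big].
$$

*Remaining terms.* The terms coming from $\operatorname{div}\bar u$ and $D_td^{-2m-3}$ contribute $C_0\Phi_k^2$ at top order in $\phi$. By the type bounds, every other integrand is at most $C_k\omega W$ times one of

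$$
\Phi_i\Phi_j\ \ (i<k),\qquad \Phi_i\Psi_j,\qquad \Psi_i\Psi_j,\qquad \Psi_j\Psi_{k+1},
$$

with $i,j\le k$. Young's inequality now gives

$$
\begin{aligned}
\frac{dE}{dt}\le\int\omega W\Big\{&-c_0\Psi_{k+1}^2+(C_0+k\beta)\Phi_k^2+C_k\sum_{j<k}\Phi_j^2+C_k(1+M\eta)^2\sum_{j\le k}\Psi_j^2\\
&-c_0M\min(1,|y|^4)\sum_{j\le k}(\Phi_j^2+\Psi_j^2)\Big\},
\end{aligned}
$$

where $C_0$ is locally bounded in $m$.

*Choice of parameters.* First take $k\ge2C_0+2$. Next choose $M$ so that

$$
c_0My_0^4\ge C_0+k\sup|\beta|+4C_k+1 .
$$

Finally choose $Y\ge1$ so large, and $\tau$ so small, that $M\eta\le1$ for $|y|\ge Y$ and $Y\tau^b\le1$. Then

$$
\frac{dE}{dt}+c\mathcal D\le C\int_{|y|\le Y}\omega W\Big(\sum_{j<k}\Phi_j^2+\sum_{j\le k}\Psi_j^2\Big).
$$

The right side involves one derivative fewer than $\mathcal D$. By Sobolev interpolation on the fixed ball $|y|\le Y$, it is at most $\frac c2\mathcal D+C\mathcal I$. This proves (i).

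*Nonlinear terms.* For the truncated background $d\le4$, so for $m\ge0$ the right side of (3.3) is at most $C\sqrt E$. In the first equation of (3.2), integrate $v\cdot\nabla\nabla^j\phi$ by parts. In the second, for $j\ge1$, move one derivative from $\nabla^jN$ onto the other factors.

The differentiated nonlinearities are then sums of products carrying at most $k+1$ derivatives in total, with at most $k$ on any factor $\phi$. Since $k\ge5$, at most one factor in each product has more than $k-2$ derivatives. Estimate the factor of highest order in weighted $L^2$, and the others by (3.3). The total contribution is at most $C\sqrt E\,\mathcal D$, which is absorbed if $\epsilon_1$ is small. The errors $e_1,e_2$ contribute at most $C\sqrt E\le C$. This proves (ii). $\square$

## 4. Proof of Theorem 2

### 4.1. Finitely many unstable directions

Let $s=-\log\tau$ and

$$
\xi(s,y)=(\xi_1,\xi_2)=(\phi,\tau^{1-b}v)(t,\tau^by).
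$$

About the exact background, (3.2) becomes an autonomous system $\partial_s\xi=\mathcal L\xi+\mathcal N(\xi)$. In these variables

$$
E=e^{2mbs}\|\xi\|_{k,m}^2,\qquad \tau\mathcal I\asymp e^{2mbs}\|\xi\|_{L^2(B_Y)}^2, \tag{4.1}
$$

where

$$
\|\xi\|_{k,m}^2=\sum_{j\le k}\int\langle y\rangle^{2j-2m-3}e^{M\langle y\rangle^{-1/b}}\Big(|\nabla^j\xi_1|^2+\langle y\rangle^{2/b-2}|\nabla^j\xi_2|^2\Big)dy .
$$

Fix $n\ge\sup_{0\le m\le3}k_0(m)$. Let $X$ be the Hilbert space obtained by completing $C_c^\infty$ in $\|\cdot\|_{n,3}$. If $\Omega=\mathbb R^3$, we use only radial pairs throughout; all the operations below preserve this class.

**Lemma 7.** The equation $\partial_s\xi=\mathcal L\xi$ defines a strongly continuous semigroup $S(s)$ on $X$. The essential spectral radius of $S(1)$ is at most $e^{-3b}$.

*Proof.* Fix Schwartz data in the variable $y$. Solve the linearized system about the truncated background on $\mathbb R^3$, starting at time $s'$. This linear hyperbolic–parabolic system has smooth coefficients that are constant outside a compact set, so it is well posed in $H^\infty$.

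Since $\tau\mathcal I\le E$, Lemma 6(i) gives $dE/ds\le CE$ for every $m$ and all large $k$, uniformly in $s'$. Translate the starting time to $0$ and let $s'\to\infty$. A subsequence converges, locally with all derivatives, to a Schwartz solution of $\partial_s\xi=\mathcal L\xi$. Lemma 6(i) for the exact background gives uniqueness in this class and the bound $\|\xi(s)\|_X\le e^{Cs}\|\xi(0)\|_X$. The semigroup extends to $X$ by density.

Lemma 6(i) and (4.1) also give

$$
e^{6b}\|S(1)\xi\|_X^2\le\|\xi\|_X^2+C\int_0^1\|S(s)\xi\|_{L^2(B_Y)}^2\,ds .
$$

Let $\xi^i$ be unit vectors converging weakly to $0$. The restriction map $X\to L^2(B_Y)$ is compact, so the integral tends to $0$ by dominated convergence. Hence $\limsup\|S(1)\xi^i\|_X\le e^{-3b}$.

Consequently, if $P_i$ are finite-rank orthogonal projections increasing to the identity, then $\limsup\|S(1)(I-P_i)\|\le e^{-3b}$. This bounds the essential norm of $S(1)$. $\square$

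Outside the disc of radius $e^{-3b}$, the spectrum of $S(1)$ therefore consists of isolated eigenvalues of finite multiplicity. Fix $m\in(0,1)$ such that the circle of radius $e^{-mb}$ misses the spectrum. Let $\Pi$ be the Riesz projection for the part of the spectrum outside this circle. It is real, has finite rank, and commutes with $S(s)$. Moreover,

$$
\|e^{mbs}S(s)(I-\Pi)\|\le Ce^{-cs}. \tag{4.2}
$$

On $\operatorname{Ran}\Pi$ we have $e^{mbs}S(s)=e^{s\mathcal A}$, where the eigenvalues of the matrix $\mathcal A$ have positive real parts. Choose an inner product on $\operatorname{Ran}\Pi$, with norm $|\cdot|$, such that

$$
(\mathcal Ap,p)\ge c|p|^2 . \tag{4.3}
$$

Since $C_c^\infty$ is dense in $X$, there is a linear map $J:\operatorname{Ran}\Pi\to C_c^\infty$ with $\Pi J=I$.

### 4.2. Localization

We return to the nonlinear problem about the truncated background. From now on $E,\mathcal D,\mathcal I,Y$ refer to $k=n+2$ and the exponent $m$ just chosen.

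We will choose, in this order, a large radius $\ell$, a small $\delta>0$, and a small $T$. We require that $B_\ell$ contain $B_Y$ and the supports of all the functions $Jp$, and that

$$
\delta\le\min(1,\epsilon_1),\qquad T\le\delta^2,\qquad 2\ell T^b\le1 .
$$

Constants $c,C$ below are independent of $\ell,\delta,T$.

Put $s_0=-\log T$. For $p\in\operatorname{Ran}\Pi$ with $|p|\le\delta$, solve (3.2) with initial data

$$
\xi(s_0)=e^{-mbs_0}Jp .
$$

Initially, $(\rho-\rho_\infty,u)\in C_c^\infty(\Omega)$ and $E\le C\delta^2$.

Let $\chi_\ell(y)=\chi(y/\ell)$ and $\zeta=e^{mbs}\chi_\ell\,\xi$. The background is exact on the support of $\chi_\ell$. Therefore

$$
\partial_s\zeta=(\mathcal L+mb)\zeta+G,\qquad 
G=e^{mbs}\big(\chi_\ell\,\mathcal N(\xi)-[\mathcal L,\chi_\ell]\xi\big),\qquad \zeta(s_0)=Jp .
$$

We claim that, while $E\le\delta$,

$$
\|G\|_X^2\le\sigma\min(E,\tau\mathcal D),\qquad \sigma=C/\ell+C_\ell\,\delta. \tag{4.4}
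$$

The commutator is a first-order operator supported in $\ell\le|y|\le2\ell$. By the type bounds, it is bounded from $\|\cdot\|_{n+1,3}$ to $\|\cdot\|_{n,3}$, uniformly in $\ell$. On this annulus, changing the weight exponent from $3$ to $m$ gains a factor $\ell^{2m-6}$ in the squared norm, and $\tau\omega\asymp\ell^{-1/b}$. So the commutator contributes at most

$$
C\ell^{2m-6+1/b}\min(E,\tau\mathcal D)\le C\ell^{-1}\min(E,\tau\mathcal D).
$$

For the nonlinear term, the algebra property of Sobolev spaces gives

$$
\|\chi_\ell\,\mathcal N(\xi)\|_X\le C_\ell\|\xi\|_{H^{n+2}(B_{2\ell})}^2,\qquad 
e^{2mbs}\|\xi\|_{H^{n+2}(B_{2\ell})}^2\le C_\ell\min(E,\tau\mathcal D).
$$

Since $s\ge0$, these estimates prove (4.4).

### 4.3. The bootstrap

Suppose that the solution exists on $[s_0,s_1]$ and satisfies

$$
|\Pi\zeta|\le\delta,\qquad E\le\delta \tag{4.5}
$$

there. By (4.3),

$$
\frac d{ds}|\Pi\zeta|^2\ge c|\Pi\zeta|^2-C\|G\|_X^2 . \tag{4.6}
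$$

Integrate this inequality, using $|\Pi\zeta(s_1)|\le\delta$. Estimate $(I-\Pi)\zeta$ by Duhamel's formula, (4.2) and Young's convolution inequality. Together these give

$$
\int_{s_0}^{s_1}\|\zeta\|_X^2\,ds\le C\delta^2+C\int_{s_0}^{s_1}\|G\|_X^2\,ds .
$$

We have $dt=\tau\,ds$, and $\tau\mathcal I\le C\|\zeta\|_X^2$ because $\ell\ge Y$. By (4.4), over the corresponding interval of $t$,

$$
\int\mathcal I\,dt\le C\delta^2+C\sigma\int\mathcal D\,dt .
$$

Lemma 6(ii) now yields

$$
\sup E+c\int\mathcal D\,dt\le C\delta^2+CT+C\sigma\int\mathcal D\,dt .
$$

Choose $\ell$ large and then $\delta$ small, so that $\sigma$ is small. Since $T\le\delta^2$, we obtain

$$
E\le C\delta^2\le\delta/2\qquad\text{on }[s_0,s_1]. \tag{4.7}
$$

Now (4.4) gives $\|G\|_X^2\le C\sigma\delta^2$. If $\sigma$ is small enough, (4.6) implies

$$
\frac d{ds}|\Pi\zeta|^2>0\qquad\text{at any time in }[s_0,s_1]\text{ where }|\Pi\zeta|=\delta . \tag{4.8}
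$$

### 4.4. Selection of the data

Let $s_*(p)$ be the supremum of those $s_1\ge s_0$ for which the solution exists and (4.5) holds on $[s_0,s_1]$. Suppose that $s_*(p)<\infty$ for every $|p|\le\delta$.

On a bounded interval of $s$, (4.7) bounds the $H^{n+2}$ norm of the solution. So the solution extends beyond $s_*(p)$. By (4.7) again, the condition in (4.5) that fails must be the first, and $|\Pi\zeta(s_*(p))|=\delta$. If $\Pi=0$, this is already a contradiction.

Otherwise, (4.8) and continuous dependence show that $s_*$ is continuous in $p$, and that $s_*(p)=s_0$ when $|p|=\delta$. Thus $p\mapsto\Pi\zeta(s_*(p))$ is a continuous retraction of a finite-dimensional closed ball onto its boundary. This contradicts Brouwer's theorem.

Hence, for some $p$, the solution exists on $[0,T)$ and satisfies $E\le C\delta^2$ throughout. By (3.3),

$$
|\log\rho-\bar\theta|\le C\delta\,d^{\,m},\qquad |u-\bar u|\le C\delta\,d^{\,m+1-1/b}. \tag{4.9}
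$$

Since $\tau^b\le d\le4$, we conclude that

$$
\rho\asymp d^{-a/b},\qquad |u|\le Cd^{1-1/b}.
$$

This gives the positive lower bound on $\rho$, boundedness away from the origin, and the upper bounds $\|\rho\|_\infty\le C\tau^{-a}$ and $\|u\|_\infty\le C\tau^{b-1}$.

For $y$ in a bounded set and $\tau$ small, $d=\tau^b\langle y\rangle$. So (4.9) gives

$$
\tau^a\rho(t,\tau^by)=R(y)+O(\tau^{mb}),\qquad \tau^{1-b}u(t,\tau^by)=U(y)+O(\tau^{mb}).
$$

Since $R>0$ and $U\not\equiv0$, the matching lower bounds follow. This proves Theorem 2. $\square$
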